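\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\def\CC{{\mathbb C}}\def\RR{{\mathbb R}}\def\ZZ{{\mathbb Z}}\def\QQ{{\mathbb Q}}\def\EE{{\mathbb E}}
\def\scrJ{{\mathcal J}}\def\scrS{{\mathcal S}}\def\scrU{{\mathcal U}}\def\scrY{{\mathcal Y}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\SL{\operatorname{SL}}\def\Sp{\operatorname{Sp}}\def\Mp{\operatorname{Mp}}
\def\diag{\operatorname{diag}}
\def\sn{\mathsf n}\def\sm{\mathsf m}
\newcommand{\smatr}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[Fluctuations of unipotent orbits]{On the fluctuations of unipotent orbits in arithmetic quotients of $\mathrm{SL}(2,\mathbb C)$}
\author{Claude}
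\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the central limit theorem can fail for a one-parameter unipotent flow on $\Gamma\backslash\mathrm{SL}(2,\mathbb C)$ even when the observable is a tempered cusp form with integrable correlations. For the cusp forms given by odd theta series, the ergodic integrals are renormalized by a diagonal flow on a quotient of the metaplectic cover of $\mathrm{Sp}(4,\mathbb R)$. For these observables we obtain a functional limit theorem with a non-Gaussian limit, square-root cancellation along every dense orbit of an algebraic point, and a sharp almost sure growth rate.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}
Let $G=\SL(2,\CC)$, let $\Gamma$ be a lattice in $G$, and let $\mu$ be the invariant probability measure on $X=\Gamma\backslash G$. Put $n_z=\smatr1z01$. Averages over large pieces of orbits of the horospherical subgroup $N=\{n_z:z\in\CC\}$ are controlled by the spectrum of $X$. Edwards \cite{Ed} made this precise, building on work of Burger \cite{Bu} and Str\"ombergsson \cite{St}. Much less is known when the piece is a single line in $N$, that is, for the integrals
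\[
S_Tf(p)=\int_0^Tf(pu_t)\,dt,\qquad u_t=n_t\quad(t\in\RR).
\]
Ratner's theorem \cite{Ra} gives the limit of $S_Tf(p)/T$. For arithmetic $\Gamma$, Lindenstrauss, Mohammadi and Wang \cite{LMW} proved a polynomial rate with a small exponent. We are concerned with the true size of $S_Tf$ and with its distribution.

For horocycle flows on compact surfaces these questions were treated by Flaminio and Forni \cite{FF} and by Bufetov and Forni \cite{BF}. The central limit theorem fails there, and correlations are in general not integrable. Tang \cite{Ta} found a similar failure for cocompact lattices in $\mathrm{SO}(n,1)$ with very small Laplace eigenvalues, where the integrals grow faster than $\sqrt T$. Neither mechanism is present for a smooth vector $f$ in a tempered subrepresentation of $L^2(X)$. Its correlations under $u_t$ are $O(t^{-2}\log t)$, so the variance of $S_Tf$ grows at most linearly, and one is led to expect a Gaussian limit. Zero entropy does not rule this out; see \cite{DDKN,CS}. We show that this expectation is false, and we determine what happens instead for a natural family of cusp forms.

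Write $e(s)=e^{2\pi is}$. Let $c:\QQ(i)\to\CC$ be a non-zero odd function which, for some integer $M\geq1$, is supported on $M^{-1}\ZZ[i]$ and periodic modulo $M\ZZ[i]$. Let $\psi$ be an odd Schwartz function on $\CC$, and let $\omega$ be the Weil representation of $G$ on $L^2(\CC)$. The function
\begin{equation}\label{fdef}
f(g)=\Re\sum_{m\in\QQ(i)}c(m)\,\big(\omega(g)\psi\big)(m)
\end{equation}
is left invariant under a subgroup $\Gamma$ of finite index in $\SL(2,\ZZ[i])$ which depends only on $c$ (see Section \ref{functionals}). From now on $\Gamma$ is this lattice, and we call $f$ a \emph{theta form}. We say that $f$ is \emph{non-degenerate} if $\psi$ does not vanish identically on $\RR\cup i\RR$. An example is given by $\psi(\zeta)=\zeta e^{-\pi|\zeta|^2}$, for which
\[
f\big(n_z\diag(r,r^{-1})\big)=r^2\,\Re\sum_mc(m)\,m\,e^{-\pi r^2|m|^2}e\big(\tfrac12\Im(zm^2)\big)\qquad(r>0).
\]
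Every theta form is a bounded smooth cusp form lying in a tempered subrepresentation of $L^2(X)$, and its correlations are $O(t^{-2})$ (Lemma \ref{spectral}). In particular the integral
\[
\sigma^2=\int_\RR\int_Xf(pu_t)f(p)\,d\mu(p)\,dt
\]
converges.

\begin{thm}\label{main}
Let $f$ be a non-degenerate theta form, and let $p\in X$ be distributed according to a probability measure $\nu\ll\mu$. As $T\to\infty$, the processes
\[
B_T(s)=T^{-1/2}S_{sT}f(p),\qquad s\geq0,
\]
converge in law in $C([0,\infty))$ to a process $B$ which does not depend on $\nu$. The process $B$ has stationary increments, is self-similar of index $\frac12$, and satisfies $\EE B(s)B(s')=\sigma^2\min(s,s')$ with $\sigma^2>0$. For $q>0$,
\[
\EE|B(1)|^q<\infty\quad\Longleftrightarrow\quad q<8.
\]
In particular, $T^{-1/2}S_Tf$ has a limit law, and this law is not Gaussian.
\end{thm}

The limit is explicit. Regarding $\CC^2$ as $\RR^4$ embeds $G$ in $\Sp(4,\RR)$, and in its metaplectic cover $\Mp$. The integrals $\int\chi\,dB$ are distributed like certain theta series of genus two on a quotient $\Lambda\backslash\Mp$; see \eqref{Fdef}.

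The same description gives information about individual orbits. For $h\in\Sp(4,\RR)$ and $T>0$, put
\begin{equation}\label{Ydef}
\scrY(h)=\max_{m\in\ZZ^4\setminus\{0\}}|mh|^{-1/2},\qquad d_T=\diag(1,T,1,T^{-1}).
\end{equation}

\begin{thm}\label{pointwise}
Let $f$ be a theta form. Then for all $g\in G$ and $T\geq2$,
\[
|S_Tf(\Gamma g)|\ll_f T^{1/2}\,\scrY(gd_T)\log T .
\]
\end{thm}

\begin{cor}\label{algebraic}
Let $f$ be a theta form. If $g\in G$ has algebraic entries and the orbit $\{\Gamma gu_t:t\in\RR\}$ is dense in $X$, then
\[
|S_Tf(\Gamma g)|\ll_{f,g,\varepsilon}T^{1/2+\varepsilon}\qquad\text{for all }\varepsilon>0,\ T\geq1.
\]
\end{cor}

The implied constant in the corollary is ineffective. For typical points, the growth exceeds what the law of the iterated logarithm would allow.

\begin{thm}\label{loglaw}
Let $f$ be a non-degenerate theta form. For $\mu$-almost every $p$,
\[
\limsup_{T\to\infty}\frac{|S_Tf(p)|}{T^{1/2}(\log T)^{\alpha}}=\begin{cases}\infty&\text{if }\alpha\leq\frac18,\\0&\text{if }\alpha>\frac18.\end{cases}
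\]
\end{thm}

To our knowledge, Theorem \ref{main} is the first non-degenerate limit theorem on the scale $\sqrt T$ for a non-horospherical unipotent flow on a semisimple quotient. Likewise, we know of no earlier instance of square-root cancellation along specific dense orbits of such a flow.

The proofs rest on one observation. In the Schr\"odinger model, $u_t$ acts on functions of $\zeta=x+iy$ as multiplication by $e(txy)$. Integrating up to time $T$ therefore confines $\psi$ to a neighbourhood of width $1/T$ of the two coordinate axes. No element of $G$ can widen such a neighbourhood while preserving its length. The element $d_T$ of the larger group does this for one axis, and a symmetry takes care of the other. In this way $T^{-1/2}S_Tf$, once smoothed, becomes a \emph{fixed} function on $\Lambda\backslash\Mp$ evaluated at $gd_T$, up to a small error.

The use of the Weil representation and a diagonal flow to study quadratic exponential sums is due to Marklof \cite{Ma}, and a functional limit theorem for such sums was proved by Cellarosi and Marklof \cite{CM}. For several variables, see G\"otze and Gordin \cite{GG}, Marklof and Welsh \cite{MW}, and Griffin, Marklof and Osman \cite{GMO}. These works are the closest to ours in method. They concern sums over lattice points, while we apply the method to a mixing flow. In genus two, the sums in \cite{GMO} have tail exponent $6$; our exponent is $8$ because our theta series are odd. We also use Margulis' thickening argument, the Borel--Cantelli argument of Kleinbock and Margulis \cite{KM}, and the known link between the subspace theorem and diagonal flows (cf.\ \cite{BdS}).

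We stress that our results concern theta forms only. They disprove the general central limit theorem, but they do not give the limit law for an arbitrary observable. We do not know whether a Gaussian limit holds for tempered observables orthogonal to all theta forms, or when $\Gamma$ is cocompact.

\section{Preliminaries}\label{prelims}
Vectors are rows, and matrices act on them from the right. Implied constants may depend on $c$, on $\psi$, and on the weight $\chi$ introduced in Section \ref{intform}. Our references for the Weil representation and theta series are \cite{We,Ig,LV}.

\subsection{The Symplectic Group}
We identify $(\zeta,\eta)\in\CC^2$ with
\[
(\Re\zeta,\Im\zeta,\Im\eta,\Re\eta)\in\RR^4 .
\]
Then $\ZZ[i]^2=\ZZ^4$, and the standard symplectic form becomes $\Im(\zeta\eta'-\eta\zeta')$. This embeds $G$ in $\Sp(4,\RR)$, with $\SL(2,\ZZ[i])\subset\Sp(4,\ZZ)$. Note that $G$ acts transitively on $\RR^4\setminus\{0\}$.

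For $2\times2$ real matrices $A$ and $Q$, with $\det A>0$ and $Q$ symmetric, set
\[
\sn(Q)=\smatr IQ0I,\qquad \sm(A)=\smatr A00{{}^tA^{-1}} .
\]
These elements form a connected group, which lifts to the double cover $\Mp$. So does $G$, being simply connected. The lifts are unique, and we use the same symbols for them. We have $d_T=\sm(\diag(1,T))$ and $u_t=\sn\smatr0tt0$, so that
\begin{equation}\label{conj}
u_Td_T=d_Tu_1 .
\end{equation}
We also put $b_j=\sm(\diag(2^{-j},2^j))$ for $j\in\ZZ$.

Let $K'\subset\Mp$ and $\Lambda_0\subset\Mp$ be the preimages of $\mathrm U(2)$ and $\Sp(4,\ZZ)$. Every $h\in\Mp$ can be written as
\begin{equation}\label{iwasawa}
h=\sn(Q)\,\sm(A)\,k,\qquad A=\smatr1u01\smatr{r_1}00{r_2},\quad r_1,r_2>0,\quad k\in K'.
\end{equation}
In these coordinates Haar measure is $r_1^{-5}r_2^{-3}\,dQ\,du\,dr_1\,dr_2\,dk$. A \emph{Siegel set} is obtained by restricting $Q$ and $u$ to bounded sets and requiring $r_1/r_2\geq\delta$ and $r_2\geq\delta$ for some $\delta>0$. By reduction theory \cite{Bo}, some Siegel set surjects onto $\Lambda_0\backslash\Mp$, and every Siegel set maps to $\Lambda_0\backslash\Mp$ with bounded multiplicity.

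\subsection{The Weil Representation}
The Weil representation $\omega$ of $\Mp$ acts unitarily on $L^2(\RR^2)=L^2(\CC)$, and smoothly on the Schwartz space $\scrS$. It preserves parity, and
\begin{equation}\label{weil}
\omega(\sn(Q))\phi(\xi)=e\big(\tfrac12\xi Q\,{}^t\xi\big)\phi(\xi),\qquad
\omega(\sm(A))\phi(\xi)=(\det A)^{1/2}\phi(\xi A).
\end{equation}
On $G$ this reads
\[
\omega(n_z)\phi(\zeta)=e\big(\tfrac12\Im(z\zeta^2)\big)\phi(\zeta),\qquad
\omega(\diag(a,a^{-1}))\phi(\zeta)=|a|\,\phi(a\zeta).
\]
The element $\smatr0{-1}10$ acts as a constant multiple of the Fourier transform with kernel $e(\pm\Im(\zeta\zeta'))$. In particular, writing $\zeta=x+iy$,
\begin{equation}\label{uaction}
\omega(u_t)\phi(x,y)=e(txy)\phi(x,y).
\end{equation}

Define an antilinear map by $\scrJ\phi(\zeta)=\overline{\phi(i\zeta)}$. It commutes with the two displayed families of operators and with the Fourier transform. Hence it commutes with each $\omega(g)$, $g\in G$, up to a scalar. These scalars form a character of $G$, which must be trivial. Thus
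\begin{equation}\label{Jcomm}
\scrJ\omega(g)=\omega(g)\scrJ\qquad(g\in G).
\end{equation}

\subsection{Theta Functionals}\label{functionals}
A \emph{theta functional} is a map $\ell(\phi)=\sum_{m\in\QQ^2}c(m)\phi(m)$ on $\scrS$, where for some $M$ the function $c$ is supported on $M^{-1}\ZZ^2$ and periodic modulo $M\ZZ^2$. We use the transformation law of theta series with rational characteristics in the following form: \emph{the space of theta functionals is stable under $\ell\mapsto\ell\circ\omega(\gamma)$ for $\gamma\in\Lambda_0$, and each of its elements is fixed by a subgroup of finite index in $\Lambda_0$.} The odd functionals form a stable subspace. They satisfy $c(0)=0$.

Let $c_1=c$ be the function in \eqref{fdef}, and put $c_2(m)=\overline{c(im)}$. The corresponding functionals are related by $\ell_2(\phi)=\overline{\ell_1(\scrJ^{-1}\phi)}$. The functions $c_1,c_2$ are linearly independent. Indeed, $c_2=\lambda c_1$ would give $c(-m)=|\lambda|^2c(m)$, whereas $c$ is odd and non-zero.

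Fix a subgroup $\Lambda$ of finite index in $\Lambda_0$ which fixes $\ell_1$ and $\ell_2$, and let $\Gamma=\Lambda\cap G$. (The existence of such lattices goes back to Kubota \cite{Ku}.) Let $Z=\Lambda\backslash\Mp$, with invariant probability measure $\mu_Z$. For $l=1,2$ and $\phi\in\scrS$, we define a function on $Z$ by
\[
\Theta_l(h;\phi)=\ell_l(\omega(h)\phi).
\]
By \eqref{Jcomm},
\begin{equation}\label{Jtheta}
\Theta_1(g;\scrJ^{-1}\phi)=\overline{\Theta_2(g;\phi)}\qquad(g\in G).
\end{equation}
We write $\psi_1=\psi$ and $\psi_2=\scrJ\psi$. Then $f(g)=\frac12\sum_l\Theta_l(g;\psi_l)$, and $f$ is non-degenerate exactly when $\psi_1$ and $\psi_2$ do not both vanish identically on $\RR$.

\begin{lem}\label{spectral}
A theta form $f$ is a bounded smooth cusp form. It lies in a tempered subrepresentation of $L^2(X)$, and $\int_Xf(pu_t)f(p)\,d\mu(p)\ll(1+|t|)^{-2}$.
\end{lem}
\begin{proof}
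The space $X$ is covered by finitely many translates, under $\SL(2,\ZZ[i])$, of a set of elements $n_z\diag(r,r^{-1})k$ with $z$ bounded, $r\geq\delta$ and $k\in\mathrm{SU}(2)$. On each translate, for odd $\phi\in\scrS$, the function $\Theta_l(\cdot\,;\phi)$ has the form
\[
r\sum_{m\neq0}c'(m)\,e\big(\tfrac12\Im(zm^2)\big)\phi_k(rm),\qquad\phi_k=\omega(k)\phi,
\]
where $c'$ defines an odd theta functional. This has no constant term, and it decays rapidly as $r\to\infty$.

Haar measure on $G$ is $r^{-5}\,dz\,dr\,dk$. We apply Parseval's identity in $z$ and absorb the diagonal subgroup of $\mathrm{SU}(2)$ into the $r$-integral. With $m$ running over a fixed lattice, this gives
\[
\|\Theta_l(\cdot\,;\phi)\|_{L^2(X)}^2\ll\int_{\mathrm{SU}(2)}\int_\CC|\phi_k(\zeta)|^2|\zeta|^{-4}\sum_{0<|m|\leq|\zeta|/\delta}|m|^2\,d\zeta\,dk\ll\|\phi\|_2^2 .
\]
The odd functions form an irreducible representation of $G$. Indeed, an operator on them which commutes with $\omega(N)$ is multiplication by an even function, and this function is constant if the operator also commutes with the diagonal matrices. By Schur's lemma, $\langle\Theta_l(\cdot\,;\phi),\Theta_{l'}(\cdot\,;\phi')\rangle_{L^2(X)}$ is a constant multiple of $\langle\phi,\phi'\rangle$.

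For odd $\phi,\phi'\in\scrS$ and $r\geq1$,
\[
\langle\omega(\diag(r,r^{-1}))\phi,\phi'\rangle=r^{-1}\int_\CC\phi(\zeta)\overline{\phi'(\zeta/r)}\,d\zeta\ll r^{-2},
\]
uniformly over $\mathrm{SU}(2)$-translates of $\phi$ and $\phi'$. The matrix coefficients thus lie in $L^{2+\varepsilon}(G)$ for all $\varepsilon>0$, and the representation is tempered \cite{CHH}.

Finally, by \eqref{uaction} the correlation equals $\iint e(txy)\varphi(x,y)\,dx\,dy$, where $\varphi\in\scrS$ is a linear combination of the products $\psi_l\overline{\psi_{l'}}$. By stationary phase this is $\varphi(0)|t|^{-1}+O(t^{-2})$, and $\varphi(0)=0$.
\end{proof}

\section{An Integral Formula}\label{intform}
Fix a real-valued $\chi\in C_c^\infty(\RR)$, and put $\widehat\chi(s)=\int\chi(t)e(ts)\,dt$. In this section we express the $\chi$-weighted integral of $\omega(u_t)\psi$ as a sum of $d_T$-translates of vectors which hardly depend on $T$.

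We need two partitions of unity. Let $\kappa$ be a smooth radial function on $\CC$, equal to $1$ for $|\zeta|\leq1$ and to $0$ for $|\zeta|\geq2$, and set $\kappa_j(\zeta)=\kappa(2^{-j}\zeta)-\kappa(2^{1-j}\zeta)$. Let $\beta$ be a smooth, real, even function on $\CC\setminus\{0\}$, homogeneous of degree $0$, such that $\beta(\zeta)+\beta(i\zeta)=1$ and $\beta=0$ where $|y|\geq2|x|$. Then $\beta=1$ on the real axis. For $l=1,2$ and $j\in\ZZ$, define the odd functions
\[
\varphi_{l,j}(\zeta)=\kappa_0(\zeta)\beta(\zeta)\psi_l(2^j\zeta),\qquad
\Psi_{l,j}(x,y)=\widehat\chi(xy)\,\varphi_{l,j}(x,0).
\]
At every point of $\RR^2$ we have
\begin{equation}\label{sumPsi}
\sum_{j\in\ZZ}\big(\omega(b_j)\Psi_{l,j}\big)(x,y)=\widehat\chi(xy)\,\psi_l(x,0).
\end{equation}

\begin{prop}\label{formula}
Let $T\geq1$, and let $j_0\leq0$ be the integer with $1\leq4^{j_0}T<4$. There are odd functions $\Psi^*_T,\Psi_{l,j,T}\in\scrS$ such that
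\begin{align*}
T^{-1/2}\int_\RR\chi(t/T)\,\omega(u_t)\psi\,dt={}&\omega(d_Tb_{j_0})\Psi_T^*\\
&+\sum_{j>j_0}\Big(\omega(d_Tb_j)\Psi_{1,j,T}+\scrJ^{-1}\omega(d_Tb_j)\Psi_{2,j,T}\Big),
\end{align*}
with convergence in $\scrS$. For every continuous seminorm $\|\cdot\|$ on $\scrS$, uniformly in $j$ and $T$,
\[
\|\Psi_{l,j}\|\ll2^{-|j|},\qquad\|\Psi_{l,j,T}-\Psi_{l,j}\|\ll2^{-|j|}(4^jT)^{-1},\qquad\|\Psi_T^*\|\ll2^{j_0}.
\]
\end{prop}
\begin{proof}
By \eqref{uaction}, the left-hand side is $T^{1/2}\widehat\chi(Txy)\psi(x,y)$. We multiply it by
\[
1=\kappa(2^{-j_0}\zeta)+\sum_{j>j_0}\kappa_j(\zeta)\big(\beta(\zeta)+\beta(i\zeta)\big);
\]
the resulting series converges in $\scrS$. Since $\chi$ is real, $\scrJ$ commutes with multiplication by $\widehat\chi(Txy)$. It therefore maps the term containing $\kappa_j(\zeta)\beta(i\zeta)$ to $T^{1/2}\widehat\chi(Txy)\kappa_j\beta\psi_2$. By \eqref{weil},
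\[
\omega(d_Tb_j)\Psi(x,y)=T^{1/2}\Psi(2^{-j}x,2^jTy).
\]
So the identity holds if we put $\epsilon_j=(4^jT)^{-1}$, $\varphi^*(\zeta)=\kappa(\zeta)\psi(2^{j_0}\zeta)$, and
\[
\Psi_{l,j,T}(x,y)=\widehat\chi(xy)\varphi_{l,j}(x,\epsilon_jy),\qquad
\Psi_T^*(x,y)=\widehat\chi(xy)\varphi^*(x,\epsilon_{j_0}y).
\]

The function $\varphi_{l,j}$ is supported where $\frac15\leq|x|\leq2$, and each of its $C^n$-norms is $O_n(2^{-|j|})$. This follows from rapid decay when $j>0$, and from $\psi_l(0)=0$ when $j\leq0$. On the strip $\frac15\leq|x|\leq2$, the function $\widehat\chi(xy)$ and all its derivatives decay rapidly in $y$. This proves the first bound. The second follows in the same way from $\epsilon_j\leq1$ and
\[
\varphi_{l,j}(x,\epsilon_jy)-\varphi_{l,j}(x,0)=\epsilon_jy\int_0^1(\partial_y\varphi_{l,j})(x,s\epsilon_jy)\,ds .
\]
Finally, $\frac14<\epsilon_{j_0}\leq1$. Hence $\Psi^*_T$ is supported in a fixed compact set, and its $C^n$-norms are $O_n(2^{j_0})$.
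\end{proof}

\section{The Height Function and Translates of $X$}\label{height}
We regard the function $\scrY$ of \eqref{Ydef} as a function on $\Mp$ and on $Z$. By Minkowski's theorem, $\scrY\gg1$. If $\|h'\|$ denotes the operator norm, then $\|h'^{-1}\|=\|h'\|$ for symplectic $h'$, and so
\begin{equation}\label{Ylip}
\scrY(hh')\leq\|h'\|^{1/2}\,\scrY(h).
\end{equation}

\subsection{Typical Points}
\begin{lem}\label{Ymoment}
For $0<q<8$ we have $\sup_{T>0}\int_X\scrY(gd_T)^q\,d\mu(\Gamma g)<\infty$.
\end{lem}
\begin{proof}
For measurable $\varphi\geq0$ on $\CC^2$, Siegel's formula states that
\[
\int_X\sum_{m\in\ZZ[i]^2\setminus\{0\}}\varphi(mg)\,d\mu(\Gamma g)=C\int_{\CC^2}\varphi,
\]
with $C<\infty$. (Unfold the sum over primitive vectors, and use $\sum_{a\in\ZZ[i]\setminus\{0\}}|a|^{-4}<\infty$.) Take for $\varphi$ the indicator function of $\{w:|wd_T|<R^{-2}\}$. As $\det d_T=1$, this gives $\mu\{\scrY(gd_T)>R\}\ll R^{-8}$, uniformly in $T$.
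\end{proof}

Let $e_4=(0,0,0,1)$, and let $P\subset\Sp(4,\RR)$ be the stabilizer of the line $\RR e_4$. Since $P$ also preserves $e_4^\perp=\{w:w_2=0\}$, conjugation $h\mapsto d_T^{-1}hd_T$ increases no matrix entry of an element of $P$ when $T\geq1$. As $G$ is transitive on lines, the Lie algebra of $G$ has a linear complement $\mathfrak r$ in $\mathfrak{sp}(4,\RR)$ which is contained in the Lie algebra of $P$. This complement has two properties:
\begin{itemize}
\item[(a)] the map $(g,V)\mapsto g\exp V$, from $G\times\mathfrak r$ to $\Mp$, is a local diffeomorphism for small $V$;
\item[(b)] $d_T^{-1}\exp(V)d_T\to1$ as $V\to0$ in $\mathfrak r$, uniformly for $T\geq1$.
\end{itemize}

The group $\Mp$ has property (T), so its action on $Z$ is exponentially mixing (cf.\ \cite{Co} and \cite[\S3]{KM}). That is, there are $\delta>0$ and an $L^2$-Sobolev norm $\|\cdot\|_W$ such that, for smooth $\varphi,\varphi'$ and $T\geq1$,
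\begin{equation}\label{mixing}
\Big|\int_Z\varphi(zd_T)\varphi'(z)\,d\mu_Z-\int_Z\varphi\,d\mu_Z\int_Z\varphi'\,d\mu_Z\Big|\ll T^{-\delta}\|\varphi\|_W\|\varphi'\|_W .
\end{equation}

\begin{lem}\label{equi}
If $\Gamma g$ has law $\nu\ll\mu$, then $\Lambda gd_T$ converges in law to $\mu_Z$ as $T\to\infty$.
\end{lem}
\begin{proof}
Let $\varphi\in C_c(Z)$. By approximation in $L^1$, it suffices to find the limit of $\int_G\rho(g)\varphi(\Lambda gd_T)\,dg$ for a probability density $\rho\in C_c(G)$. Replace $g$ by $g\exp V$, and average over $V$ in a small ball of $\mathfrak r$. By (b) and the uniform continuity of $\varphi$, this changes the integral by an arbitrarily small amount, uniformly in $T\geq1$. By (a), the law of $\Lambda g\exp V$ is absolutely continuous with respect to $\mu_Z$. Hence, by mixing, the new integral tends to $\int\varphi\,d\mu_Z$.
\end{proof}

\subsection{Algebraic Points}
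We use Schmidt's subspace theorem \cite{Sc}: if $L_1,\dots,L_k$ are independent linear forms on $\RR^k$ with algebraic coefficients, and $\varepsilon>0$, then the non-zero solutions $m\in\ZZ^k$ of $\prod_l|L_l(m)|\leq|m|^{-\varepsilon}$ lie in finitely many proper rational subspaces.

\begin{lem}\label{subspace}
If $g\in G$ has algebraic entries and $\{\Gamma gu_t\}$ is dense in $X$, then $\scrY(gd_T)\ll_{g,\varepsilon}T^\varepsilon$ for all $\varepsilon>0$ and $T\geq1$.
\end{lem}
\begin{proof}
Let $L_1(m),\dots,L_4(m)$ be the coordinates of $mg$. If the conclusion fails, there are $\varepsilon>0$, $T_n\to\infty$ and $m_n\in\ZZ^4\setminus\{0\}$ such that
\[
|L_1(m_n)|,\ T_n|L_2(m_n)|,\ |L_3(m_n)|,\ T_n^{-1}|L_4(m_n)|\ \leq\ T_n^{-\varepsilon}.
\]
In particular $|m_n|\ll T_n$. Let $W$ be a rational subspace of least dimension $k$ which contains $m_n$ for infinitely many $n$, and keep only these $n$. We claim that
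\begin{equation}\label{sandwich}
e_4\in Wg\subset\{w:w_2=0\}.
\end{equation}

Suppose not. If $L_2\neq0$ on $W$, choose $k$ of the four forms, including $L_2$, which are independent on $W$. Otherwise $e_4\notin Wg$, so $L_1$ and $L_3$ have no common zero on $W\setminus\{0\}$, and we choose $k$ independent forms among these two. In both cases, the product of the chosen forms at $m_n$ is at most $T_n^{-\varepsilon}$ in absolute value. For $k=1$ this is impossible. For $k\geq2$ we apply the subspace theorem to the lattice $W\cap\ZZ^4$, and find a smaller rational subspace containing infinitely many $m_n$. This contradiction proves \eqref{sandwich}.

If $w_2=0$, then $wu_t=w+tw_1e_4$. By \eqref{sandwich}, $u_t$ therefore preserves $Wg$, and it acts unipotently there. Let $w_0\in\bigwedge^k\ZZ^4$ represent $W$. Then $w_0gu_t=w_0g$ for all $t$, so the orbit lies in $\{\Gamma h:w_0g\in w_0\Gamma h\}$. This set is closed, because $w_0\Gamma$ is discrete. It has measure zero, because $1\leq k\leq3$ and so the stabilizer of $w_0g$ is a proper closed subgroup of $G$. Thus the orbit is not dense.
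\end{proof}

\section{Theta Functions in the Cusp}\label{cusp}
\subsection{Upper Bounds}
\begin{lem}\label{upper}
There is a continuous seminorm $\|\cdot\|$ on $\scrS$ such that $|\Theta_l(h;\phi)|\leq\|\phi\|\,\scrY(h)$ for $l=1,2$ and all $h\in\Mp$, $\phi\in\scrS$.
\end{lem}
\begin{proof}
Write $h=\gamma h'$, with $\gamma\in\Lambda_0$ and $h'$ in a fixed Siegel set, and use the coordinates \eqref{iwasawa} for $h'$. The functional $\ell_l\circ\omega(\gamma)$ belongs to a finite set of odd theta functionals. Hence, with $m$ running over a fixed lattice,
\[
|\Theta_l(h;\phi)|\ll(r_1r_2)^{1/2}\sum_{m\neq0}|(\omega(k)\phi)(mA)| .
\]
On the Siegel set we have $|mA|\gg r_2|m|$ and $r_2\gg1$. As $K'$ is compact, the right-hand side is $O(\|\phi\|\,r_1^{1/2}r_2^{-5/2})=O(\|\phi\|\,r_1^{1/2})$ for a suitable seminorm. Finally, $|(0,0,1,0)h'|=r_1^{-1}$, so $\scrY(h)=\scrY(h')\geq r_1^{1/2}$.
\end{proof}

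We now define the function which describes the limit:
\begin{equation}\label{Fdef}
F_\chi(h)=\Re\sum_{l=1}^2\sum_{j\in\ZZ}\Theta_l\big(h;\omega(b_j)\Psi_{l,j}\big).
\end{equation}
In view of \eqref{sumPsi}, it is the real part of the sum of the theta series attached to the two functions $\widehat\chi(xy)\psi_l(x,0)$. These are not Schwartz functions, which is why we keep the sum over $j$.

By Lemma \ref{upper}, \eqref{Ylip} and Proposition \ref{formula}, the $j$th term is $O(2^{-|j|}\scrY(hb_j))=O(2^{-|j|/2}\scrY(h))$. So the series converges locally uniformly, $F_\chi$ is continuous on $Z$, and $F_\chi\ll\scrY$. Applying Lemma \ref{upper} to $(\omega(h')-1)\omega(b_j)\Psi_{l,j}$ for each of the finitely many $j$ with $|j|\leq J$, and then letting $J\to\infty$, we also get
\begin{equation}\label{Fcont}
\sup_{h}\frac{|F_\chi(hh')-F_\chi(h)|}{\scrY(h)}\longrightarrow0\qquad\text{as }h'\to1 .
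\end{equation}

Write $S_T^\chi f(p)=\int_\RR\chi(t/T)f(pu_t)\,dt$.

\begin{prop}\label{renorm}
For all $g\in G$ and $T\geq1$,
\[
T^{-1/2}S_T^\chi f(\Gamma g)=F_\chi(gd_T)+O\big(T^{-1/4}\scrY(gd_T)\big).
\]
In particular, $S_T^\chi f(\Gamma g)\ll T^{1/2}\scrY(gd_T)$.
\end{prop}
\begin{proof}
Apply $\phi\mapsto\Re\Theta_1(g;\phi)$ to the identity of Proposition \ref{formula}, and use \eqref{Jtheta}. With $h=gd_T$, we obtain
\[
T^{-1/2}S_T^\chi f(\Gamma g)=\Re\Theta_1(hb_{j_0};\Psi_T^*)+\Re\sum_{l=1}^2\sum_{j>j_0}\Theta_l(hb_j;\Psi_{l,j,T}).
\]
By Lemma \ref{upper} and the bound $\scrY(hb_j)\leq2^{|j|/2}\scrY(h)$, this differs from $F_\chi(h)$ by
\[
\ll\scrY(h)\Big(\sum_{j\leq j_0}2^{-|j|/2}+\sum_{j>j_0}2^{-|j|/2}(4^jT)^{-1}\Big)\ll2^{j_0/2}\scrY(h)\ll T^{-1/4}\scrY(h).\qedhere
\]
\end{proof}

\subsection{Large Values}
\begin{lem}\label{large}
Suppose that $f$ is non-degenerate and $\int\chi\neq0$. There is $a>0$ such that, for all large $R$, the set
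\[
E_R=\{z\in Z:|F_\chi(z)|\geq aR,\ \scrY(z)\leq R/a\}
\]
satisfies $\mu_Z(E_R)\geq aR^{-8}$.
\end{lem}
\begin{proof}
Since $c_1$ and $c_2$ are linearly independent, there are $m\in\QQ^2\setminus\{0\}$ and $x_0\in\RR\setminus\{0\}$ such that
\begin{equation}\label{nonzero}
c_1(m)\psi_1(x_0,0)+c_2(m)\psi_2(x_0,0)\neq0 .
\end{equation}
Choose $\gamma\in\SL(2,\ZZ)$ with $m\gamma=(0,m_2)$, where $m_2>0$. For $h$ as in \eqref{iwasawa} and odd $\phi\in\scrS$, formula \eqref{weil} gives
\[
\Theta_l(\sm(\gamma)h;\phi)=(r_1r_2)^{1/2}\sum_{m'}c_l(m')\,e\big(\tfrac12(m'\gamma)Q\,{}^t(m'\gamma)\big)\,(\omega(k)\phi)(m'\gamma A).
\]
This is periodic in $Q$ with respect to a fixed lattice; let $D$ be a fundamental parallelepiped.

Consider the character $e(\frac12m_2^2Q_{22})$. It arises exactly from the terms $m'=\pm m$, and these two terms are equal. It does not occur in the complex conjugate series. Also $(0,m_2)A=(0,m_2r_2)$. Hence the Fourier coefficient of $Q\mapsto F_\chi(\sm(\gamma)h)$ at this character is $(r_1r_2)^{1/2}w(k,r_2)$, where
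\[
w(k,r_2)=\sum_{l,j}c_l(m)\big(\omega(kb_j)\Psi_{l,j}\big)(0,m_2r_2).
\]
This series converges locally uniformly, because \eqref{Fdef} does. So $w$ is continuous.

Take $k=\sm(A_0)$, with $A_0$ a rotation, and choose $A_0$ and $r_2$ so that $(0,m_2r_2)A_0=(x_0,0)$. By \eqref{sumPsi}, $w(k,r_2)$ is then $\widehat\chi(0)$ times the expression in \eqref{nonzero}, and so is non-zero. We may therefore fix a compact set $O\subset K'\times(0,\infty)$ of positive measure on which $|w|$ is bounded below.

Let $\Omega_R$ be the set of $h$ with $Q\in D$, $|u|\leq\frac12$, $R^2\leq r_1\leq2R^2$ and $(k,r_2)\in O$. Its Haar measure is $\asymp R^{-8}$, and for $R\geq1$ it lies in a fixed Siegel set. Each $h\in\Omega_R$ is the product of $\sm(\diag(r_1,1))$ and an element of a fixed compact set. Thus $\scrY(\sm(\gamma)h)=\scrY(h)\asymp R$, and $F_\chi(\sm(\gamma)h)\ll R$.

On the other hand, the Fourier coefficient just computed shows that the mean of $|F_\chi(\sm(\gamma)h)|$ over $Q\in D$ is $\gg R$. Consequently $|F_\chi(\sm(\gamma)h)|\gg R$ on a fixed positive proportion of $\Omega_R$. Since $\sm(\gamma)\Omega_R$ maps to $Z$ with bounded multiplicity, the lemma follows.
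\end{proof}

\section{Proofs of the Main Results}\label{proofs}
\subsection{Proofs of Theorem \ref{pointwise} and Corollary \ref{algebraic}}
Let $\tau$ be a smooth real function equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Put $\chi_+(t)=\tau(t)-\tau(2t)$ and $\chi_-(t)=\chi_+(-t)$. Then, for some real $\chi_0\in C_c^\infty(0,1)$,
\[
1_{(0,1)}(t)=\chi_0(t)+\sum_{k\geq1}\big(\chi_+(2^kt)+\chi_-(2^k(t-1))\big).
\]
Since $f$ is bounded, it follows that for $T\geq1$,
\begin{equation}\label{whitney}
S_Tf(p)=S^{\chi_0}_Tf(p)+\sum_{\substack{L=2^{-k}T\geq1\\k\geq1}}\big(S_L^{\chi_+}f(p)+S_L^{\chi_-}f(pu_T)\big)+O(1).
\end{equation}
By \eqref{conj} we have $gu_Td_L=gd_Tu_1d_{L/T}$. Hence \eqref{Ylip} shows that, for $L\leq T$,
\[
\scrY(gd_L)+\scrY(gu_Td_L)\ll(T/L)^{1/2}\,\scrY(gd_T).
\]
By Proposition \ref{renorm}, each of the $O(\log 2T)$ terms in \eqref{whitney} is therefore $O(T^{1/2}\scrY(gd_T))$ when $p=\Gamma g$. This proves Theorem \ref{pointwise}. Corollary \ref{algebraic} now follows from Lemma \ref{subspace}.\qed

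\subsection{Proof of Theorem \ref{main}}
Let $1\leq q<8$. By Proposition \ref{renorm} and Lemma \ref{Ymoment}, $\|S_L^\chi f\|_{L^q(\mu)}\ll_qL^{1/2}$ for $L\geq1$. We insert this in \eqref{whitney} and use the invariance of $\mu$. Together with the trivial bound for $|t-t'|<1$, this gives
\begin{equation}\label{moments}
\|S_tf-S_{t'}f\|_{L^q(\mu)}\ll_q|t-t'|^{1/2}\qquad(t,t'\geq0).
\end{equation}
By Kolmogorov's criterion with $q=4$, the processes $B_T$ are tight under $\mu$. By absolute continuity they are tight under $\nu$ as well.

For real $\chi\in C_c^\infty(0,\infty)$, integration by parts gives
\[
T^{-1/2}S_T^\chi f=-\int_0^\infty\chi'(s)B_T(s)\,ds.
\]
By Lemma \ref{Ymoment}, the error term in Proposition \ref{renorm} tends to zero in probability, under $\mu$ and hence under $\nu$. Lemma \ref{equi} and the continuity of the functions $F_\chi$ now show that any subsequential limit $B$ satisfies
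\begin{equation}\label{law}
\Big(-\int_0^\infty\chi'(s)B(s)\,ds\Big)_\chi\ \overset{\text{law}}=\ \big(F_\chi(z)\big)_\chi,\qquad z\sim\mu_Z,
\end{equation}
in the sense of finite-dimensional distributions. Countably many of the functionals on the left separate the continuous paths starting at $0$. So \eqref{law} determines the law of $B$. This proves convergence, and shows that the limit does not depend on $\nu$.

To find the properties of $B$ we may take $\nu=\mu$. The invariance of $\mu$ gives stationary increments, and the identity $B_{\lambda T}(s)=\lambda^{-1/2}B_T(\lambda s)$ gives self-similarity. By \eqref{moments}, $\EE|B(1)|^q<\infty$ for $q<8$, and second moments converge. By Lemma \ref{spectral}, $\EE B_T(s)^2\to\sigma^2s$. Since the increments are stationary, this yields the stated covariance.

Suppose that $\EE|B(1)|^8<\infty$. Then $\|B(s)\|_8=s^{1/2}\|B(1)\|_8$, so Minkowski's inequality and \eqref{law} give $F_\chi\in L^8(Z)$ for every real $\chi\in C_c^\infty(0,\infty)$. But if $\int\chi\neq0$, then Lemma \ref{large} gives $\mu_Z\{|F_\chi|\geq R\}\gg R^{-8}$ for all large $R$, and so $F_\chi\notin L^8(Z)$. Hence $\EE|B(1)|^8=\infty$. In particular $B(1)$ is not almost surely zero, and $\sigma^2>0$.\qed

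\begin{remark}
The failure of the central limit theorem is not confined to theta forms. Let $f$ be as in Theorem \ref{main}, and let $f'$ be any real observable on $X$. Then $T^{-1/2}S_T(f'+\lambda f)$ has a Gaussian limit for at most one $\lambda\in\RR$. Indeed, if there were two such values, a non-zero multiple of $B(1)$ would be distributed as a difference of two Gaussian variables, and would have finite moments of all orders.
\end{remark}

\subsection{Proof of Theorem \ref{loglaw}}
Let $\alpha>\frac18$. Choose $\alpha'\in(\frac18,\alpha)$ and $q\in(2,8)$ with $q\alpha'>1$. Dyadic chaining, applied to \eqref{moments}, gives
\[
\Big\|\sup_{0\leq t\leq T}|S_tf|\Big\|_{L^q(\mu)}\ll T^{1/2}\sum_{k\geq0}2^{k/q-k/2}\ll T^{1/2}.
\]
So the event $\sup_{t\leq2^n}|S_tf|>2^{n/2}n^{\alpha'}$ has measure $O(n^{-q\alpha'})$. The Borel--Cantelli lemma shows that the upper limit in the theorem is almost surely zero.

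It remains to treat $\alpha=\frac18$. Fix a real $\chi\in C_c^\infty(0,1)$ with $\int\chi\neq0$, and let $a$ and $E_R$ be as in Lemma \ref{large}. By \eqref{Fcont} and \eqref{Ylip}, there is a symmetric neighbourhood $\scrU$ of the identity in $\Mp$ such that, for all large $R$,
\begin{equation}\label{thick}
|F_\chi|\geq\tfrac12aR\quad\text{and}\quad\scrY\leq2R/a\qquad\text{on }E_R\,\scrU^2 .
\end{equation}

Put $R_n=(n\log n)^{1/8}$ and $\pi_n=\mu_Z(E_{R_n})$, for $n$ large. Lemma \ref{large} gives $\sum\pi_n=\infty$. Let $H_n$ be the convolution of $1_{E_{R_n}}$ with a fixed smooth probability density supported in $\scrU$. Then $H_n\geq0$ vanishes outside $E_{R_n}\scrU$, its integral is $\pi_n$, and $\|H_n\|_W\ll\pi_n^{1/2}$. By \eqref{mixing}, the variance of $\sum_{n\leq n_1}H_n(zd_{e^n})$ with respect to $\mu_Z$ is
\[
\ll\sum_{n,n'\leq n_1}e^{-\delta|n-n'|}(\pi_n\pi_{n'})^{1/2}\ll\sum_{n\leq n_1}\pi_n .
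\]
By Chebyshev's inequality, these increasing sums tend to infinity almost everywhere. Thus, for almost every $z\in Z$, we have $zd_{e^n}\in E_{R_n}\scrU$ for infinitely many $n$.

By property (a) of Section \ref{height} and Fubini's theorem, for almost every $g\in G$ there are arbitrarily small $V\in\mathfrak r$ such that $z=\Lambda g\exp V$ has this property. By (b), it follows that $\Lambda gd_{e^n}\in E_{R_n}\scrU^2$ for infinitely many $n$. For these $n$, with $T=e^n$ large, \eqref{thick} and Proposition \ref{renorm} give
\[
|S_T^\chi f(\Gamma g)|\geq\tfrac14a\,T^{1/2}(\log T\,\log\log T)^{1/8}.
\]
Since $|S_T^\chi f|\leq\|\chi'\|_1\sup_{0\leq t\leq T}|S_tf|$, the quotient $|S_tf(\Gamma g)|/(t^{1/2}(\log t)^{1/8})$ is unbounded as $t\to\infty$.\qed

\end{document}
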